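\documentclass{amsart}
\usepackage{palatino}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\title{A Markov Theorem for Simple Braid Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A simple braid system is a tuple of half twists in a braid group whose product is trivial. It is the monodromy of a braided surface, and every closed oriented surface in four-space is isotopic to the closure of one. We prove that two such systems have smoothly isotopic closures exactly when they are related by Hurwitz moves, conjugation and stabilization. Thus Kamada's four dimensional Markov theorem holds without non-simple branch points and without braid ambient isotopy, and smooth isotopy of surfaces becomes a relation defined inside the braid groups. The proof assigns a braid monodromy to a surface which is not braided, in such a way that at most three strands take part in any change. We also obtain the corresponding theorem for immersed surfaces with double points.
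\end{abstract}

\maketitle

\section{Introduction}

Two theorems turn classical knot theory into algebra. By Alexander \cite{A}, every oriented link is the closure of a braid. By Markov \cite{Ma}, the braid is unique up to conjugation and stabilization.

One dimension higher, the role of a closed braid is played by a surface in a disc bundle which is a branched cover of the base. Such surfaces were introduced by Rudolph \cite{Ru} and Viro, and their theory was developed by Kamada \cite{Ka1,Ka2,Ka3}. The same notion in other dimensions appears in the work of Hansen \cite{Ha}, Carter and Kamada \cite{CK}, Etnyre and Furukawa \cite{EF}, and Kolay \cite{Ko1,Ko2}. A braided surface is encoded by its braid monodromy. In this article we determine, in terms of the monodromy alone, when two braided surfaces are isotopic in $\R^4$.

Unless stated otherwise we work in the smooth category. Surfaces are closed and oriented, and need not be connected.

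\subsection{Braid systems}
A \emph{band} in the braid group $B_m$ is a conjugate of $\sigma_1^{\pm1}$. A \emph{simple braid system} of degree $m$, or just a \emph{system}, is a tuple $b=(b_1,\dots,b_k)$ of bands with $b_1\cdots b_k=1$. It determines a surface in $\R^4$ called its \emph{closure}, see Subsection~\ref{closure}. The isotopy class of the closure is unchanged by the following moves:
\begin{itemize}
\item a \emph{Hurwitz move}, which replaces $(b_i,b_{i+1})$ by $(b_ib_{i+1}b_i^{-1},b_i)$;
\item \emph{conjugation} of all the entries by one element of $B_m$;
\item \emph{stabilization}, which replaces $b$ by the system $(b_1,\dots,b_k,\sigma_m,\sigma_m^{-1})$ of degree $m+1$.
\end{itemize}
Systems related by the first two moves and their inverses are \emph{equivalent}. Systems related by all three and their inverses are \emph{Markov equivalent}.

\begin{example}
The empty system of degree one and its stabilization $(\sigma_1,\sigma_1^{-1})$ both close up to the unknotted sphere. Repeating the pair $\sigma_1,\sigma_1^{-1}$ a total of $g+1$ times in $B_2$ gives the unknotted surface of genus $g$.
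\end{example}

\begin{question}\label{Q}
If two simple braid systems have isotopic closures, are they Markov equivalent?
\end{question}

\subsection{Braiding surfaces in four-space}
Let us recall what is known. Alexander's theorem generalizes in the best possible form.

\begin{thm}[Viro; Kamada \cite{Ka1}; see also Hughes \cite{Hu}]\label{VK}
Every closed oriented surface in $\R^4$ is isotopic to the closure of a simple braid system.
\end{thm}

The known generalization of Markov's theorem uses a larger class of objects, the piecewise linear \emph{two-dimensional braids}, whose branch points may be cones on arbitrary unknotted closed braids.

\begin{thm}[Kamada \cite{Ka2,Ka3}]\label{KM}
Two piecewise linear two-dimensional braids have isotopic closures if and only if they are related by braid ambient isotopies, conjugations, stabilizations and destabilizations.
\end{thm}

A braid ambient isotopy is any ambient isotopy through two-dimensional braids. Branch points may merge and separate in an uncontrolled way along it, even when both ends are simple, and it is not given by a list of moves on monodromies. So Theorem~\ref{KM} does not answer Question~\ref{Q}, which is the problem of a Markov theorem for \emph{simple} two-dimensional braids. To our knowledge this problem has been open since Kamada's work.

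\subsection{Main results}
We answer Question~\ref{Q} affirmatively.

\begin{thm}\label{main}
For simple braid systems $b$ and $b'$ the following are equivalent.
\begin{enumerate}
\item The closures of $b$ and $b'$ are smoothly isotopic as oriented surfaces in $\R^4$.
\item The systems $b$ and $b'$ are Markov equivalent.
\item The systems $b$ and $b'$ can be turned into the same system by equivalences and stabilizations, without destabilizing either of them.
\end{enumerate}
\end{thm}

With Theorem~\ref{VK}, this gives a bijection between smooth isotopy classes of surfaces and Markov classes of systems. For instance, the complement of the closure of $b$ has fundamental group $G(b)=\langle x_1,\dots,x_m\mid b_i(x_j)=x_j\rangle$, where $B_m$ acts by the Artin action \cite{Ka3}, and the closure has Euler characteristic $2m-k$. So the smooth unknotting conjecture becomes a statement about braid groups.

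\begin{cor}
Every smooth $2$-knot with infinite cyclic group is smoothly unknotted if and only if every system $b$ of degree $m$ and length $2m-2$ with $G(b)\cong\Z$ is Markov equivalent to the empty system of degree one.
\end{cor}

If squares of bands are also allowed as entries, we get the \emph{singular systems}, which describe immersed surfaces with transverse double points \cite{Ka4}.

\begin{thm}\label{imm}
Two singular systems have smoothly ambient isotopic closures if and only if they are Markov equivalent.
\end{thm}

Our method shares some tools with the approach of Kolay \cite{Ko2} to lifting branched covers. There, after Hansen \cite{Ha}, an embedding is replaced by its braid monodromy, and a branch point is studied through the braid surrounding it. Sheets are added one at a time by inserting a pair $(\eta,\eta^{-1})$, and three-strand questions are settled in $SL_2(\Z)$. All of these tools appear in our proof, though none of the lifting theorems of that paper.

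Given a surface in $\C\times\C$, we cut the region where the first projection reverses orientation into discs, and trade each disc for a new sheet. This is Alexander's trick, as in the piecewise linear braiding theorems \cite{Ka3,Ko1}, but we perform it only on the monodromy. We then show that the choices do not matter, on the pattern of the proof of Markov's theorem by Lambropoulou and Rourke \cite{LR}. For a generic choice of discs all branch points are simple. In a one-parameter family at most three strands come together, and with three strands the possible changes are Hurwitz moves.

\section{Background}

\subsection{The closure of a system}\label{closure}
We write $\R^4=\C\times\C$, and call the factors the \emph{base} and the \emph{fibre}. The base is regarded as a subset of $S^2=\C\cup\{\infty\}$.

A system of degree $m$ is the braid monodromy of a compact surface $F\subset D^2\times\C$ which is a branched cover of the unit disc $D^2$, has distinct branch values, and has the constant fibre $\{1,\dots,m\}$ near $\partial D^2$. Near a branch point we may take $F$ to be parametrized by
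\begin{equation}\label{std}
z\mapsto (y_0+z^2,\;w_0+cz)\qquad\text{or}\qquad z\mapsto (y_0+z^2,\;w_0+c\bar z),\qquad c\neq0.
\end{equation}
Choose $H$ so that $|\operatorname{Im}w|<H$ for all $(y,w)\in F$. The closure is obtained by attaching to $F$ the $m$ caps
\[
\{(r(s)e^{i\theta},\;j+ih(s))\},\qquad j=1,\dots,m.
\]
Here $r$ increases from $1$ to a nondegenerate maximum $2$ and then decreases to $0$, with no other critical point. The function $h$ is nondecreasing, vanishes at the start, has $h'>0$ at the maximum of $r$, and equals $H$ once $r$ has dropped below $3/2$.

It is standard that the isotopy class of the closure depends only on the Markov class of the system \cite{Ru,Ka3}. This is the implication $(2)\Rightarrow(1)$ of Theorem~\ref{main}.

\subsection{Recognizing a stabilization}
We view a braid group as a mapping class group of the plane with marked points, so that a band is a positive or negative half twist about an arc.

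\begin{lem}\label{recog}
Let $R$ be a ray from a marked point $a$ to infinity, missing the other marked points. Suppose a system contains a consecutive pair $(\eta,\eta^{-1})$ whose arc meets $R$ exactly in its endpoint $a$, and the arcs of all other entries miss $R$. Then, up to equivalence, it is a stabilization of the system obtained by deleting this pair and forgetting $a$.
\end{lem}

\begin{proof}
Hurwitz moves carry the pair to the end without changing the other entries. Now identify the marked points with $1,\dots,m+1$ by an orientation preserving homeomorphism taking $R$ to $[m+1,\infty)$ and the arc of $\eta$ to $[m,m+1]$. Then $\eta=\sigma_m^{\pm1}$ and the other entries lie in $B_m$. One more Hurwitz move fixes the sign if necessary.
\end{proof}

\subsection{Products of two bands}
Let $\rho:B_3\to SL_2(\Z)$ be the usual surjection. Its kernel is generated by $\Delta^4$, where $\Delta^2$ is the full twist, and $\rho(\Delta^2)=-I$. A band of sign $\epsilon$ maps to $T_u^\epsilon$, where $u\in\Z^2$ is primitive and $T_u(x)=x+\det(u,x)u$. As $\Delta^4$ has nonzero exponent sum, the band is determined by $\epsilon$ and $\pm u$. We call $u$ its \emph{vector}; the vectors of $\sigma_1$ and $\sigma_2$ are $(1,0)$ and $(0,1)$.

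The next lemma is elementary. Products of two positive twists are studied in general in \cite{DS}.

\begin{lem}\label{two}
Let $\beta=b_1b_2=b_1'b_2'$ be two factorizations into bands in $B_3$. Suppose that the closure of $\beta$ is the unknot, or that the vectors of $b_1,b_2$ form a basis of $\Z^2$. Then the vectors of each pair form a basis, and the pairs are related by Hurwitz moves.
\end{lem}

\begin{proof}
We have $\operatorname{tr}(T_u^{\epsilon}T_v^{\epsilon'})=2-\epsilon\epsilon'\det(u,v)^2$. The double branched cover of the closure of $\beta$ has first homology $\operatorname{coker}(\rho(\beta)-I)$. So either hypothesis gives $|2-\operatorname{tr}\rho(\beta)|=1$, and both pairs of vectors are bases.

By exponent sums, after at most one Hurwitz move $b_i$ and $b_i'$ have the same sign. Since $SL_2(\Z)$ is transitive on bases up to signs, there is $\gamma\in B_3$ with $\gamma b_i\gamma^{-1}=b_i'$ for $i=1,2$. It commutes with $\beta$. The trace of $\rho(\beta)$ is $1$ or $3$, so the integer matrices commuting with $\rho(\beta)$ form the ring of integers of $\mathbb{Q}(\sqrt{-3})$ or $\mathbb{Q}(\sqrt5)$. In both cases the units of norm one are the elements $\pm\rho(\beta)^n$. Thus $\gamma$ is a power of $\beta$ times a central element. Finally, conjugating a pair by its product amounts to two Hurwitz moves.
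\end{proof}

\subsection{Maps of surfaces to the plane}
An embedding $f=(p,g):S\to\C\times\C$ is \emph{good} if $p$ has only folds and cusps \cite{Wh}. These have the local forms
\[
p(u,v)=(u,v^2),\qquad p(u,v)=(u,v^3-uv).
\]
Let $N\subset S$ be the closure of the set where $p$ reverses orientation. For a good embedding it is a subsurface bounded by the singular curve.

A cusp is \emph{convex} if locally $N=\{u\geq3v^2\}$, and \emph{concave} if $N=\{u\leq 3v^2\}$. At a concave cusp $N\cap\{u>0\}$ has two components, which we call the \emph{horns}. The map $p|_N$ is locally injective except at concave cusps. Near a concave cusp, two distinct points of $N$ with the same image lie in different horns. The local degree $\deg_xp$ is $-1$ at interior points of $N$ and at concave cusps, $0$ at folds, and $+1$ elsewhere.

\begin{fact}[see \cite{Ri,OA}]\label{generic}
A smooth homotopy between maps $S\to\R^2$ with only folds and cusps can be $C^\infty$-approximated, relative to its ends, by one which has only folds and cusps except at finitely many times. At each such time there is one other singular point. Near it, in coordinates depending smoothly on a suitable time parameter $t$, the homotopy is $(u,v)\mapsto(u,h_t(u,v))$ with
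\[
h_t=v^3+(t\pm u^2)v\quad\text{(lips, beaks)},\qquad\text{or}\qquad h_t=v^4+tv^2+uv\quad\text{(swallowtail)}.
\]
\end{fact}

An embedding whose first component has one such exceptional point is \emph{almost good}. In Sections~\ref{Smono} and \ref{Slocal} embeddings are good or almost good. In particular $p$ is finite-to-one and $dp$ has rank at least one.

\section{Monodromy of anchored tilings}\label{Smono}

\subsection{Coarse braids}
A \emph{star} in $\C$ is a point, its centre, together with finitely many segments issuing from it in distinct directions. A \emph{coarse braid} over a connected manifold $Y$ is an $m$-sheeted covering $E\to Y$ together with a star $K(e)$ for each $e\in E$. We require that stars of distinct points of a fibre are disjoint, and that any neighbourhood of $K(e)$ contains $K(e')$ for all $e'$ near $e$. When all the stars are points, this is a braided embedding of a covering, as in \cite{Ha,Ko2}.

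A coarse braid has a monodromy $\pi_1(Y)\to B_m$, defined up to conjugation as follows. The configurations with one point in each star over $y$ form a contractible subset $C_y$ of the unordered configuration space. Let $M_y$ be the set of homotopy classes of paths from a fixed configuration to $C_y$. The group $B_m$ acts on it freely and transitively.

Choose disjoint closed disc neighbourhoods of the stars over $y$. The configurations with one point in each disc form a contractible set containing $C_{y'}$ for all $y'$ near $y$, and this identifies $M_{y'}$ with $M_y$. Two choices of discs contain a common smaller choice, so they give the same identification near $y$. Hence the sets $M_y$ form a principal $B_m$-bundle over $Y$, and we take its monodromy.

\subsection{Tilings and anchors}
Fix a horizontal line $\ell$ in the fibre. From now on all embeddings have $g(S)$ strictly below $\ell$.

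A \emph{patch} is a closed disc $Q\subset N$ on which $p$ is injective and whose boundary consists of finitely many smooth arcs. At a fold or cusp, each of these arcs must either run along $\partial N$ or be transverse to it. So near a concave cusp a patch contains one horn and misses the other, or misses both.

A \emph{tiling} is a finite set of patches, the \emph{tiles}, which cover $N$, have disjoint interiors, and whose boundaries form a finite graph. Cusps and exceptional points on this graph count as vertices. We ask that $p$ be injective on the graph near each vertex; for a good embedding this is automatic from the local forms.

A tiling of a good embedding is \emph{generic} if every interior point of $N$ lies in at most three tiles, every fold point in at most two, every convex cusp in one, and every concave cusp in two. Generic tilings exist: choose two tiles at each concave cusp, and cut the rest of $N$ along a fine trivalent graph.

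\begin{defi}\label{adm}
Consider a finite list of pairs $(Q,a)$, where $Q$ is a patch and $a\in\ell$ is its \emph{anchor}. The patches may overlap. For $x\in S$ put
\[
K(x)=\{g(x)\}\cup\bigcup_{(Q,a),\ x\in Q}[g(x),a].
\]
The list is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The anchors are distinct.
\item[(A2)] If $x\ne x'$ and $p(x)=p(x')$, then $K(x)\cap K(x')=\emptyset$.
\item[(A3)] If $x\in Q$ and $\xi\in\ker dp_x$ satisfy $dg(\xi)=a-g(x)$, then $x$ is a fold point and $\xi$ points into $N$.
\end{enumerate}
An \emph{anchored tiling} is a tiling with an anchor $a_Q$ for each tile $Q$, forming an admissible list.
\end{defi}

Admissibility can be checked on two entries at a time, and survives shrinking the patches. Two entries lying in a common patch impose no condition on each other except (A1).

\subsection{The branched cover of an anchored tiling}
For each tile let $\widehat Q=S^2\setminus\operatorname{int}p(Q)$. Remove the interior of every tile $Q$ from $S$, and glue in the disc $\widehat Q$ using $p|_{\partial Q}$. The result $\widehat S$ is homeomorphic to $S$. The map $p$ and the inclusions $\widehat Q\subset S^2$ define a map $\widehat p:\widehat S\to S^2$.

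\begin{lem}\label{cover}
The map $\widehat p$ is a branched cover whose degree is the number of tiles. It can be branched only at vertices. Its local degree at a point $x$ of the graph is
\[
\mu(x)=\deg_xp+\#\{Q: x\in Q\}.
\]
\end{lem}

\begin{proof}
Along an edge between tiles $Q$ and $Q'$, the discs $p(Q)$ and $p(Q')$ lie on opposite sides, and hence so do $\widehat Q$ and $\widehat Q'$. Along a fold edge of $Q$, the positive sheet lies on the same side as $p(Q)$, and so opposite to $\widehat Q$. Thus $\widehat p$ is a local homeomorphism off the vertices, and being finite-to-one it is a branched cover. The degree can be read off over $\infty$.

Let $y$ be a generic point near $p(x)$. Its preimages near $x$ in $\widehat S$ are its positive preimages near $x$ in $S$, and one point for each tile $Q\ni x$ with $y\notin p(Q)$. Each of the other tiles containing $x$ holds exactly one negative preimage of $y$. This gives the formula.
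\end{proof}

To a point of $\widehat S$ coming from $x\in S$ we assign the star $K(x)$. To an interior point of $\widehat Q$ we assign the point $a_Q$. By (A1) and (A2), distinct points of a fibre of $\widehat p$ have disjoint stars. The neighbourhood condition holds because tiles are closed and $a_Q\in K(x)$ for $x\in\partial Q$. So we obtain a coarse braid over the complement of the branch values.

\section{Local models near branch points}\label{Slocal}

\subsection{The braid surrounding a vertex}
Fix $y\in S^2$, and choose disjoint disc neighbourhoods $D_e$ of the stars of the points $e\in\widehat p^{-1}(y)$. Over a small disc about $y$ the surface $\widehat S$ falls into \emph{pieces}, one for each $e$, whose stars lie in $D_e$. So the monodromy around $y$ is a product of commuting braids $\beta_e$, where $\beta_e$ is supported in $D_e$ and has $\mu(e)$ strands.

\begin{lem}\label{unknot}
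For every vertex $x$, the closure of $\beta_x$ is the unknot.
\end{lem}

\begin{proof}
Near $x$, the edges at $x$ have images which meet only at $p(x)$. Choose a small smooth disc $U$ about $p(x)$ whose boundary crosses each of these images once, transversally. Let $V$ be the component of $p^{-1}(U)$ containing $x$. Each tile $Q\ni x$ meets $\partial V$ in one arc $\alpha_Q$. Let $D$ be a large rectangle in the fibre, with top side on $\ell$, containing all the stars. We work in the three-sphere $\partial(U\times D)$.

For each tile $Q\ni x$ consider the disc
\[
\{(p(z),w): z\in\alpha_Q,\ w\in[g(z),a_Q]\}\ \cup\ (U\times\{a_Q\}).
\]
By (A1) and (A2) it meets $f(\partial V)$ only in $f(\alpha_Q)$, and two such discs meet only at common endpoints of their arcs. Slide each arc $f(\alpha_Q)$ across its disc. The resulting curve runs monotonically around $\partial U$, staying in the stars of the piece at $x$, and is vertical over finitely many points. Tilting the vertical parts turns it into the closure of $\beta_x$, which is connected.

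It remains to see that $f(\partial V)$ is unknotted. Since $f$ is an immersion and $dp_x\neq0$, there is a real linear function $\lambda$ on the fibre such that $(p,\lambda\circ g)$ is injective near $x$. Hence $f(\partial V)$ has a diagram without crossings on the annulus $\partial U\times\R$.
\end{proof}

Call an anchored tiling \emph{simple} if $\mu\leq2$ everywhere. Generic anchored tilings are simple, by Lemma~\ref{cover}. The only two-strand braids with unknotted closure are $\sigma_1^{\pm1}$, so for a simple anchored tiling every nontrivial $\beta_e$ is a band. Listing these bands along a system of arcs to the branch values gives a simple braid system, well defined up to equivalence. (Bands over the same branch value commute, so their order is immaterial.) We call it the \emph{system of the anchored tiling}.

\subsection{Families of tilings}
In a \emph{family} of anchored tilings $\T_t$, the embedding $f_t$ varies smoothly, each tile moves by a continuous isotopy, and each anchor moves continuously. The graph may change its combinatorial type.

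\begin{prop}\label{deform}
Suppose that in a family of anchored tilings $\mu\leq3$ at all times, and $\T_t$ is simple for all but finitely many $t$. Then the simple members of the family have equivalent systems.
\end{prop}

\begin{proof}
It is enough to prove this for $t$ near an arbitrary time $t_0$. Over a small disc about any $y\in S^2$, the surface $\widehat S_t$ still falls into pieces indexed by the points $e$ over $y$ at time $t_0$, with stars in $D_e$. The piece at $e$ has degree $\mu(e)$: the count in Lemma~\ref{cover} is unchanged, because the degree of $p$ on a small neighbourhood is stable under perturbation.

Choose such discs $U_y$ about the branch values at time $t_0$. Elsewhere all pieces have degree one. So we have a coarse braid over the product of $S^2\setminus\bigcup U_y$ with a short time interval, and the monodromy outside the discs does not depend on $t$.

Now let $\T_t$ be simple. The boundary of the piece at $e$ has monodromy $\beta_e$, which permutes its $\mu(e)$ strands cyclically. So the piece contains at least $\mu(e)-1$ branch points. By the Riemann--Hurwitz formula, the total branching is the same at times $t$ and $t_0$. Hence the piece contains exactly $\mu(e)-1$ branch points, and gives a factorization of $\beta_e$ into that many bands.

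This factorization is unique up to Hurwitz moves. For $\mu(e)\leq2$ that is clear, and for $\mu(e)=3$ it follows from Lemmas~\ref{unknot} and \ref{two}. Bands from different pieces over $U_y$ commute, so Hurwitz moves sort them piece by piece. Thus the equivalence class of the whole system does not depend on $t$.
\end{proof}

\subsection{The birth of a tile}
\begin{prop}\label{birth}
Let $\T_t$, for $t>0$, be a family of simple anchored tilings. Suppose that as $t\to0$ one tile $Q_t$, with anchor $a$, shrinks to a point $x$, while the other tiles extend continuously to a simple anchored tiling $\T_0$ with $\mu(x)=1$. Suppose also that \textup{(A1)} and \textup{(A2)} hold for $\T_0$ with the pair $(\{x\},a)$ added. Then, up to equivalence, the system of $\T_t$ is a stabilization of the system of $\T_0$.
\end{prop}

\begin{proof}
We repeat the previous proof, including a disc about $p(x)$ among the $U_y$, and taking $D_x$ to be a neighbourhood of $K(x)\cup[g(x),a]$. Outside the discs, the monodromy is that of $\T_0$ with one more strand, which is constantly at $a$.

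The piece at $x$ now has two strands and trivial boundary braid. It must contain a branch point, since otherwise the new strand would form an extra component of $\widehat S_t\cong S$. So it contains at least two. The total branching has gone up by two. Hence this piece contributes a pair $(\eta,\eta^{-1})$, and every other piece contributes what it did before.

Let $R$ be the vertical ray going up from $a$. The stars of the old strands miss $R$. We can choose $D_x$ to meet $R$ in an initial segment, and the discs about the other old stars to miss $R$. Then Lemma~\ref{recog} applies.
\end{proof}

\section{Choosing anchors}

\subsection{Visible points}
\begin{lem}\label{visible}
Take finitely many disjoint stars, with centres below $\ell$ and all other endpoints on $\ell$. Let $w$ be a point below $\ell$ on none of them. Then the set of $a\in\ell$ for which $[w,a]$ misses all the stars is open and non-empty.
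\end{lem}

\begin{proof}
The \emph{shadow} of a set consists of those $a\in\ell$ for which $[w,a]$ meets it. The shadow of a point is at most a point. The shadow of a segment of a star is a point, a closed interval or a closed half-line, and has the top of the segment as an endpoint. This proves openness.

Suppose the shadows cover $\ell$. Then so do those which are not points. Take a minimal subcover, ordered from left to right. Its first member has the top of its segment at the right end, and its last member has it at the left end. So there are consecutive members, cast by segments $s$ and $s'$, such that the top $a$ of $s$ is the right end of the first and the top $a'$ of $s'$ is the left end of the second. Then $a'<a$, and both shadows contain $[a',a]$.

In the triangle $wa'a$, the segment $s$ joins the vertex $a$ to an interior point of the opposite side, and $s'$ does the same from $a'$. So they cross at a point interior to both, which is impossible.
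\end{proof}

\subsection{Small perturbations}
To perturb an admissible list we need to control (A2) for pairs of nearby points. For $x\in S$ and distinct $a,a'\in\ell$, let $C_x(a,a')$ be the closed convex cone spanned by the independent vectors $a-g(x)$ and $g(x)-a'$.

\begin{claim}\label{limit}
Let $(p_n,g_n)$ converge smoothly to the embedding $(p,g)$. Let $x_n\neq x_n'$ both converge to $x$, with $p_n(x_n)=p_n(x_n')$. After passing to a subsequence, the direction of $g_n(x_n')-g_n(x_n)$ converges to a unit vector $k\in dg(\ker dp_x)$. Let $a_n\to a$ and $a_n'\to a'\ne a$ in $\ell$.
\begin{enumerate}
\item If $g_n(x_n')\in[g_n(x_n),a_n]$ for all $n$, then $a-g(x)$ is a positive multiple of $k$.
\item If $[g_n(x_n),a_n]$ meets $[g_n(x_n'),a_n']$ for all $n$, then $k\in C_x(a,a')$. Conversely, if $k$ is interior to this cone, the segments meet for large $n$.
\end{enumerate}
\end{claim}

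\begin{proof}
In a chart, a limit of the directions of $x_n'-x_n$ lies in $\ker dp_x$, and $dg$ is injective on this kernel. This gives $k$, and (1) follows. The segments in (2) meet exactly when
\[
g_n(x_n')-g_n(x_n)=s\,(a_n-g_n(x_n))+s'\,(g_n(x_n')-a_n')
\]
with $s,s'\in[0,1]$. The left side tends to zero, so the coefficients do too, and only their signs matter.
\end{proof}

\begin{lem}\label{stable}
Let $f_t$ be a smooth family of good embeddings, and let finitely many discs $Q_t\subset N_t$ and their anchors vary continuously, forming an admissible list at $t=0$. Suppose that, in a fixed neighbourhood of each concave cusp, each $Q_t$ meets at most the horn that $Q_0$ contains. Then for small $t$ the map $p_t$ is injective on each $Q_t$, and \textup{(A1)--(A3)} hold.
\end{lem}

\begin{proof}
Condition (A1) is open. So is (A3), since the directions it forbids form a closed set. If injectivity or (A2) fails at times $t_n\to0$, we get points $x_n\in Q_{t_n}$ and $x_n'\neq x_n$ with the same image which witness the failure. We may assume that they converge. Their limits agree, as otherwise there would be a failure at $t=0$. Call the limit $x$, and let $k$ be as in Claim~\ref{limit}.

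If $x$ is a fold point, then $x_n'$ lies on the positive side, so $k$ comes from a vector pointing out of $N$. Thus in all cases (A3) and part (1) of the claim show that the segment at $x_n$ misses the centre of $K(x_n')$. So $x_n'$ must lie in one of the discs. This forces $x$ to be a concave cusp, with $x_n$ and $x_n'$ in different horns, hence in different discs, and with their segments meeting. By part (2), $k\in C_x(a,a')$, and by (A3) it is interior to this cone. At $t=0$ the two discs contain the two horns, so the converse in part (2) contradicts (A2).
\end{proof}

In particular, if $(Q,a)$ belongs to an admissible list, we may add further copies of $Q$ with distinct anchors close enough to $a$.

\subsection{Extending a list over a patch}
\begin{lem}\label{extend}
Take an admissible list, and a patch $P$ which contains no exceptional point. Then any sufficiently fine subdivision of $P$ into patches can be given anchors so that the enlarged list is admissible.
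\end{lem}

\begin{proof}
Let $x\in P$. By Lemma~\ref{visible} there is $a\in\ell$ such that $[g(x),a]$ misses the stars of the other points over $p(x)$. If $x$ is singular, we move $a$ slightly so that $a-g(x)$ is not parallel to $dg(\ker dp_x)$.

One case needs more care. Suppose $x$ is a concave cusp, $P$ contains one horn, and the other horn lies in listed patches with anchors $a_1',\dots,a_r'$. Let $k$ be the limiting direction from the first horn to the second. Among the vectors $a_i'-g(x)$, take one making the largest angle with $k$. By (A2) its segment misses the stars of the other points over $p(x)$, and by (A3) the angle is less than $\pi$. Choose $a$ close to this anchor, making a slightly larger angle. Then $k\notin C_x(a,a_i')$ for all $i$, since otherwise $a-g(x)$ would lie between $k$ and $a_i'-g(x)$.

By Claim~\ref{limit}, used as in the last proof, there are neighbourhoods $O_x$ of $x$ in $P$ and $I_x$ of $a$ in $\ell$ with the following property: any patch in $O_x$, with any unused anchor in $I_x$, can be added to the list. In a fine subdivision each patch lies in some $O_x$, and we give these patches distinct anchors from the corresponding intervals. They impose no further condition on each other, because they all lie in $P$.
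\end{proof}

Applying the lemma to the tiles of a generic tiling in turn, with generic subdivisions, we obtain:

\begin{cor}
Every good embedding has a generic anchored tiling.\qed
\end{cor}

\section{Changing the tiling}

In this section we fix a good embedding $f$, and show that the Markov class of its system does not depend on the generic anchored tiling. We write $\T\sim\T'$ if the systems of $\T$ and $\T'$ are Markov equivalent.

\subsection{Cutting a tile}
\begin{lem}\label{cut}
Let $\T$ be a generic anchored tiling containing $(Q,a)$, and suppose the list stays admissible when $(Q,a')$ is added.
\begin{enumerate}
\item Cut $Q$ along an arc into two tiles with anchors $a$ and $a'$, so that the result $\T'$ is generic. Then $\T'\sim\T$.
\item Replacing the anchor $a$ by $a'$ does not change the Markov class.
\end{enumerate}
\end{lem}

\begin{proof}
Move the arc inside $Q$ so that the tile with anchor $a'$ shrinks to an interior point of an edge of $\partial Q$. All the resulting lists are admissible, since they come from $\T\cup\{(Q,a')\}$ by shrinking patches. The tiling is generic except at the finitely many times when an end of the arc passes a vertex. At such a time $\mu$ goes up by one at that vertex, so $\mu\leq3$. Now (1) follows from Propositions~\ref{deform} and \ref{birth}. For (2), apply (1) to the same $\T'$ with the roles of $a$ and $a'$ exchanged.
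\end{proof}

\subsection{Common refinements}
\begin{lem}\label{refine}
Let $\T$ and $\T'$ be generic anchored tilings. Let $P$ be either $N$, or a patch which is a union of tiles in both. Changing $\T$ and $\T'$ only in $P$, and preserving their Markov classes, we can arrange that they have the same tiles in $P$.
\end{lem}

\begin{proof}
Let $\Gamma$ and $\Gamma'$ be the two graphs in $P$. By Lemma~\ref{stable} and Proposition~\ref{deform} we may move them slightly. If $P=N$, then at each concave cusp both graphs have one edge entering the region $u<0$. We make these edges share a short initial segment and then part at a corner, which does not affect the horns. Elsewhere we put the graphs in general position. Their interior edges then cross transversally away from vertices, and the ends of these edges on $\partial P$ avoid each other and all other vertices of the two tilings.

Add arcs to $\Gamma\cup\Gamma'$, with ends at interior points of edges, until every face is a patch. Call the result $\Lambda$. It is generic except at the four-valent crossings, where $\mu=3$. Resolve each crossing by sliding one half of the edge of $\Gamma'$ a short way along $\Gamma$. This gives a generic graph $\Lambda_1\supset\Gamma$. Sliding along $\Gamma'$ instead gives a generic graph $\Lambda_2\supset\Gamma'$.

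Give the faces of $\Lambda$ in each tile $Q$ of $\T$ distinct anchors very close to $a_Q$, one of them equal to $a_Q$. Use the same anchors for the corresponding faces of $\Lambda_1$. A subdivision of a disc into closed discs can be obtained by repeatedly cutting a disc along an arc; this is the ear decomposition of a $2$-connected graph. So by Lemma~\ref{cut}(1), passing from $\Gamma$ to $\Lambda_1$ preserves the Markov class of $\T$. If the slides are short enough, so does passing from $\Lambda_1$ through $\Lambda$ to $\Lambda_2$, by Lemma~\ref{stable} and Proposition~\ref{deform}. Finally, Lemma~\ref{cut}(1) lets us replace $\Gamma'$ by $\Lambda_2$ in $\T'$.
\end{proof}

\subsection{Independence of the anchors}
\begin{prop}\label{indep}
Any two generic anchored tilings of $f$ have Markov equivalent systems.
\end{prop}

\begin{proof}
By Lemma~\ref{refine} we may assume that both have the same tiles $P_1,\dots,P_r$. We prove the following statement by downward induction on $j$; the case $j=0$ gives the proposition.

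\smallskip
\noindent\emph{If generic anchored tilings $\T$ and $\T'$ subdivide $P_1,\dots,P_r$, and have the same tiles and anchors in $P_1,\dots,P_j$, then $\T\sim\T'$.}
\smallskip

For $j=r$ there is nothing to prove. Assume the statement for $j$, and let $\T$ and $\T'$ agree in $P_1,\dots,P_{j-1}$. By Lemma~\ref{refine} we may assume they have the same tiles in $P_j$. After a small perturbation, the anchors used by $\T$ in $P_j$ differ from those used by $\T'$.

Form a list from the common anchored tiles in $P_1,\dots,P_{j-1}$, together with two copies of each tile in $P_j$, one with each of its anchors. This list is admissible. Indeed, any two entries both belong to $\T$, or both belong to $\T'$, or both lie in the patch $P_j$. Use Lemma~\ref{extend} to extend the list over generic subdivisions of $P_{j+1},\dots,P_r$.

Keeping in $P_j$ only the anchors of $\T$, or only those of $\T'$, gives generic anchored tilings $\T_1$ and $\T_1'$. The induction hypothesis gives $\T\sim\T_1$ and $\T'\sim\T_1'$. Changing the anchors in $P_j$ one at a time, Lemma~\ref{cut}(2) gives $\T_1\sim\T_1'$.
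\end{proof}

We denote this Markov class by $\Phi(f)$.

\section{Braiding an isotopy}

\subsection{Isotopy invariance}
\begin{prop}\label{inv}
If two good embeddings are joined by a smooth isotopy lying below $\ell$, then $\Phi$ takes the same value on them.
\end{prop}

\begin{proof}
Embeddings form an open set, so we may assume that $p_t$ is as in Fact~\ref{generic}. Near a time at which $f_t$ is good, the region $N_t$ and its cusps move by a smooth isotopy of $S$. Carry a generic anchored tiling along by this isotopy. The edge at each concave cusp stays transverse to $\partial N_t$, so Lemma~\ref{stable} applies, and $\Phi(f_t)$ is locally constant by Proposition~\ref{deform}.

It remains to cross an exceptional time $t=0$, with exceptional point $x$. Locally $N_t$ is given by one of the two signs of $\partial h_t/\partial v$. For the swallowtail the signs are exchanged by $(u,v)\mapsto(-u,-v)$. So there are four cases:
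\[
\begin{array}{clcc}
 & \quad N_t & \text{cutting line} & \mu(x)\text{ at }t=0\\[2pt]
\text{(a)} & 3v^2+u^2+t\leq0 & \text{none} & 1\\
\text{(b)} & 3v^2-u^2+t\leq0 & u=0 & 1+2=3\\
\text{(c)} & 3v^2\pm u^2+t\geq0 & v=0 & -1+2=1\\
\text{(d)} & u\leq-4v^3-2tv & v=-\sqrt{\max(0,-t)/6} & 0+2=2
\end{array}
\]
Let $B$ be a small square $|u|,|v|\leq\delta$, and put $k=\partial g/\partial v$ at $x$.

In cases (b), (c) and (d), the cutting line divides $N_t\cap B$ into two discs $Q_t$ and $Q_t'$, which vary continuously through $t=0$. Each line $u=\text{const}$ meets each disc in an interval on which $h_t$ is strictly monotone, so $p_t$ is injective on both discs. For $t\neq0$ the cutting line passes through the concave cusps and avoids the convex ones, so these tiles are generic. At $t=0$ the formulas show that $p$ is injective on their boundary graph near $x$. In case (b), distinct points of $N_t\cap B$ have distinct images. In cases (c) and (d), let $Q_t$ be the disc with the smaller values of $v$. Then for points of $Q_t$ and $Q_t'$ with the same image, the limiting direction in Claim~\ref{limit} is that of $k$.

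By Lemma~\ref{visible}, choose distinct anchors $a,a'$ whose segments from $g(x)$ miss the other sheets over $p(x)$ and are not parallel to $k$. Exchanging them replaces $C_x(a,a')$ by its negative, so we may assume $k\notin C_x(a,a')$. By Claim~\ref{limit}, for small $\delta$ the list $(Q_0,a),(Q_0',a')$ is admissible.

Complete it to an anchored tiling of $f_0$, generic away from $x$, using Lemma~\ref{extend}. Outside $B$ the region $N_t$ and its cusps move by an isotopy, and we carry the new tiles along. The lists remain admissible for small $t$. Away from $x$ this is the proof of Lemma~\ref{stable}, and at $x$ it follows from Claim~\ref{limit} and the choice of $a,a'$. Since $\mu(x)\leq3$, Proposition~\ref{deform} shows that $\Phi$ is the same on both sides of $t=0$.

In case (a), the set $N_t\cap B$ is empty for $t>0$, and for $t<0$ it is a single patch which shrinks to $x$. Choose one anchor $a$ as above, and start the list with the pair $(\{x\},a)$. The proofs of Lemmas~\ref{stable} and \ref{extend} allow this degenerate entry, so we can complete the list and carry it along as before. Proposition~\ref{deform} applies for $t\geq0$, and Proposition~\ref{birth} for $t\leq0$.
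\end{proof}

\subsection{The invariant of a closure}
A closure is not a good embedding, because of its branch points. We remove them with Whitney's perturbation of $z\mapsto z^2$ \cite{Wh}.

\begin{prop}\label{ends}
The closure of a system $b$ has arbitrarily small perturbations $f$ which are good, and for which $\Phi(f)$ is the Markov class of $b$.
\end{prop}

\begin{proof}
The construction of Section~\ref{Smono} makes sense when the positive part of the surface contains branch points of the form \eqref{std}. For the closure itself, $N$ consists of one disc in each cap. Take these as tiles, and anchor the $j$-th at the point of $\ell$ with real part $j$. All the segments go straight up, and the list is admissible. The coarse braid is $F$ over the unit disc and is trivial outside it, so its system is $b$.

We now perturb the branch points one at a time, and show that each perturbation stabilizes the system. Consider a branch point $(y_0,w_0)$. By Lemma~\ref{visible}, choose an unused anchor $a$ so that $[w_0,a]$ misses the stars of the other points over $y_0$. Rescale $z$ and the base coordinate so that $p=z^2$, and $g=w_0+e^{i\theta}z$ or $w_0+e^{i\theta}\bar z$, where $e^{i\theta}$ is the direction of $a-w_0$. Near $z=0$ replace $p$ by
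\[
p(z)=z^2+2\epsilon\bar z,
\]
with $\epsilon>0$ small and the new term cut off outside a fixed small disc. This adds to $N$ the disc $Q=\{|z|\leq\epsilon\}$. Its boundary consists of folds and of three cusps, at the points with $z^3=\epsilon^3$.

Suppose $p(z)=p(z')$, where $z'-z=re^{i\varphi}$ and $r>0$. Then $z+z'=-2\epsilon e^{-2i\varphi}$. So $z$ and $z'$ cannot both lie in $Q$, and the cusps are convex. Moreover
\[
4|z|^2=4\epsilon^2+r^2+4\epsilon r\cos3\varphi,
\]
so $z\in Q$ implies $\cos3\varphi<0$. The directions forbidden by (A3) are limits of such directions $\varphi$. The segments from $g(Q)$ to $a$ have $\varphi$ close to $0$. Hence adding $(Q,a)$ keeps the list admissible for small $\epsilon$.

Outside a small disc about $y_0$, the monodromy has only gained a constant strand at $a$. Over this disc there is a piece with three strands, in a neighbourhood of $[w_0,a]$, which is branched at the three cusps. Let $R$ be the vertical ray above $a$. Identify the braid group of this piece with $B_3$ so that $a$ is the third point, the arc of $\sigma_1$ misses $R$, and the arc of $\sigma_2$ meets $R$ only at $a$. Then the three bands satisfy $\tau_1\tau_2\tau_3=\sigma_1^{\pm1}$, where the right side is the band of the original branch point.

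To find the $\tau_i$, we start from the value $p=0$. There the three strands sit at the vertices of the triangle $z^3=-8\epsilon^3$. As the value $y$ runs along the real axis to the cusp value $3\epsilon^2$, two of the strands are at $\epsilon\pm i\sqrt{3\epsilon^2-y}$, and the third stays on the negative real axis. So this cusp gives a half twist, of some sign, about one side of the triangle. By symmetry the other cusps give half twists about the other two sides. Hence the vectors of $\tau_1$ and $\tau_2$ form a basis.

Since $\tau_1\tau_2=\sigma_1^{\pm1}\tau_3^{-1}$, Lemma~\ref{two} shows that Hurwitz moves take $(\tau_1,\tau_2,\tau_3)$ to $(\sigma_1^{\pm1},\tau_3^{-1},\tau_3)$. It also shows that the vector of $\tau_3$ is $\pm(n,1)$ for some $n$. Thus $\tau_3=\sigma_1^n\sigma_2^{\pm1}\sigma_1^{-n}$, whose arc meets $R$ only at $a$. By Lemma~\ref{recog}, the system has been stabilized.

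When all the branch points have been perturbed, the embedding is good and the anchored tiling is generic.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the closures of $b$ and $b'$ are isotopic, and choose $\ell$ above the whole isotopy. By Proposition~\ref{ends} they have small good perturbations $f$ and $f'$ such that $\Phi(f)$ and $\Phi(f')$ are the Markov classes of $b$ and $b'$. These classes are equal by Proposition~\ref{inv}. So (1) implies (2). The converse was recalled in Subsection~\ref{closure}, and (3) clearly implies (2).

To see that (2) implies (3), consider two stabilizations of systems equivalent to a given system $c$. Up to equivalence they are $(c,\eta,\eta^{-1})$ and $(c,\eta',\eta'^{-1})$. Here the arcs of $\eta$ and $\eta'$ join old marked points to new points on the boundary of a disc containing all the arcs. Take the two new points to be distinct. By Lemma~\ref{recog}, the system $(c,\eta,\eta^{-1},\eta',\eta'^{-1})$ is a stabilization of both, up to equivalence. So a destabilization followed by a stabilization can be replaced by a stabilization followed by a destabilization. Repeating this puts all the stabilizations first.
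\end{proof}

\section{Immersed surfaces}

\subsection{Double points}
The closure of a singular system is defined as in Subsection~\ref{closure}. An entry which is the square of a band gives a transverse double point between two unbranched sheets. Markov equivalent systems again have isotopic closures, and we prove the converse.

\begin{proof}[Proof of Theorem~\ref{imm}]
Let $f_t$ be the family of immersions given by an ambient isotopy between two closures. We first arrange that, at all times, $p_t$ is an orientation preserving local diffeomorphism on both sheets at every double point.

The tangent planes at a double point trace a path in the space of transverse pairs of oriented planes with a given intersection sign. This space is $GL_4^+(\R)/(GL_2^+(\R)\times GL_2^+(\R))$, which is simply connected. The pairs we want are graphs of linear maps $A,B$ from the base to the fibre with $\det(A-B)$ of a given sign. They form a connected subset containing both ends of the path. So the path can be homotoped into this subset with its ends fixed. Lift the homotopy to $GL_4^+(\R)$, taking the identity on the original path and at both ends. Cutting off the generating linear vector fields near the moving double point, and integrating, gives the required change of $f_t$. The condition is open, so it survives the perturbation in Fact~\ref{generic}.

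The preimages of double points now avoid $N_t$ and the singular set. We repeat the proof of Theorem~\ref{main}, exempting the two preimages of each double point from (A2). They have the same star, which is a single point. It is an obstacle like any other when anchors are chosen, so Lemmas~\ref{visible}, \ref{stable} and \ref{extend} are unaffected.

In Section~\ref{Slocal} we count the images of double points among the branch values, and regard the two sheets as one piece. This piece has two strands and no branching. Its monodromy is the square of a band, which we enter in the system. In a family the piece keeps exactly one double point, so its entry equals its boundary braid and does not change. The Riemann--Hurwitz counts are as before, and Lemma~\ref{recog} holds for singular systems with the same proof. Hence Propositions~\ref{deform} and \ref{birth} remain valid, and the rest of the argument applies unchanged.
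\end{proof}

\end{document}
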